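\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}
\def\Ga{\Gamma}
\def\ga{\gamma}
\def\eps{\varepsilon}
\def\bs{\backslash}
\def\FF{{\mathbb F}}
\def\ZZ{{\mathbb Z}}

\begin{document}

\title{Simple lattices in products of trees,\\ with and without strong spectral gap}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An irreducible lattice $\Ga$ in $G=G_1\times G_2$ has a strong spectral gap if
neither factor has almost invariant vectors in $L^2_0(\Ga\bs G)$. For semisimple
Lie groups without compact factors this always holds; it is a form of Selberg's
theorem on congruence subgroups. We show that it is not a consequence of
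irreducibility and simplicity. We construct a finitely presented simple group
which is a cocompact irreducible lattice in a product of two topologically simple
groups of tree automorphisms, and for which neither factor has a spectral gap.
In the other direction, we prove the strong spectral gap for a class of
Kac--Moody lattices. This class contains simple lattices in products of two trees,
which are not arithmetic and do not have Property (T).
\end{abstract}

\section{Introduction}\label{S1}

A unitary representation of a locally compact group has a \emph{spectral gap} if
it has no almost invariant vectors. For a lattice $\Ga$ in $G$, let
$L^2_0(\Ga\bs G)$ be the space of square integrable functions of mean zero, on
which $G$ acts by right translations. This representation has a spectral gap when
$\Ga$ is cocompact, and Margulis \cite[III.1.12]{Margulis} asked whether finite
covolume suffices. Bekka and Lubotzky \cite{BL} showed that it does in simple
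algebraic groups over local fields (see \cite{GLM} for semisimple groups), and
that it does not in the automorphism group of a regular tree.

For products, applications usually need more. Let $\Ga$ be a lattice in
$G=G_1\times G_2$ which is \emph{irreducible}, meaning that both of its
projections are dense. Then each factor acts ergodically on $\Ga\bs G$. Following
\cite{KS}, we say that $\Ga$ has a \emph{strong spectral gap} if the restriction
of $L^2_0(\Ga\bs G)$ to each factor has a spectral gap. When $G_2$ is totally
disconnected, a gap for $G_1$ is a \emph{uniform} gap for the ``congruence
subgroups'' $\Ga\cap(G_1\times U)$, where $U$ runs over the compact open subgroups
of $G_2$. For $\SL_2(\ZZ[1/p])$ and $G_1=\SL_2(\mathbb R)$, this is the content of
Selberg's theorem at the levels $p^k$.

Irreducible lattices in semisimple Lie groups without compact factors have a
strong spectral gap, by Margulis' arithmeticity theorem and bounds towards the
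Ramanujan conjectures; see \cite{KS,Clozel}. This fact and the closely related
local spectral gap of \cite{BIS} are inputs to recent rigidity theorems
\cite{BGL,MY}. On the other hand, much of the theory of lattices in products needs
no algebraic structure. The normal subgroup theorem, for instance, holds for
cocompact irreducible lattices in any product of two non-discrete, compactly
generated, topologically simple groups \cite{BS}. Is the strong spectral gap a
property of this kind? If not, does it ever hold for the simple lattices in
products of trees provided by \cite{BM2} and \cite{CR}? We answer these two
questions, beginning with the second.

Let $C=(c_{ij})$ be an indecomposable generalized Cartan matrix of size $n$ with
infinite Weyl group. The simply connected split Kac--Moody group of type $C$ over
$\FF_q$ acts on two locally finite buildings $X_+$ and $X_-$. Let $\Lambda$ be its
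image in $\Aut(X_+)\times\Aut(X_-)$, and let $G_\pm$ be the closures of the
projections of $\Lambda$. For $q\geq n$, the group $\Lambda$ is a non-uniform
irreducible lattice in $G_+\times G_-$ \cite{CG,Remy1}.

\begin{theorem}\label{Theo1}
Assume that, for all $i\neq j$, either $c_{ij}c_{ji}\leq 3$ or
$c_{ij}=c_{ji}=-2$. If $q>4(n-1)^2$, then $\Lambda$ has a strong spectral gap.
\end{theorem}

Suppose that $n\geq3$ and that some pair satisfies $c_{ij}=c_{ji}=-2$. Then the
lattice in Theorem~\ref{Theo1} is a finitely generated simple group \cite{CR}. The
groups $G_\pm$ are topologically simple \cite{Remy2}, and they do not have
Property (T), since they are non-trivial amalgams of open subgroups. If
$c_{ij}=-2$ for all $i\neq j$, the incidence graph of chambers and panels of
$X_\pm$ is the $(n,q+1)$-biregular tree, and $\Lambda$ is a lattice in a product
of two trees.

Our main result is the following. As in \cite{BM1,BL}, a group acting on a tree is
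called \emph{locally $\infty$-transitive} if the stabilizer of each vertex is
transitive on each sphere around that vertex.

\begin{theorem}\label{Theo2}
There exist locally finite trees $T_1,T_2$, closed subgroups $G_i$ of $\Aut(T_i)$
acting cocompactly on $T_i$, and a cocompact irreducible lattice $\Ga$ in
$G=G_1\times G_2$ such that:
\begin{itemize}
\item[(i)] $G_1$ and $G_2$ are non-discrete and topologically simple;
\item[(ii)] $\Ga$ is torsion-free, finitely presented and simple;
\item[(iii)] each of $G_1$ and $G_2$ has almost invariant vectors in
$L^2_0(\Ga\bs G)$.
\end{itemize}
There is a second example satisfying (i) and (ii), in which $T_1$ is regular, and
$G_1$ is locally $\infty$-transitive and has almost invariant vectors in
$L^2_0(\Ga\bs G)$.
\end{theorem}

Since these lattices are cocompact, the product $G$ itself does have a spectral
gap. In both examples, the congruence graphs $(\Ga\cap(G_1\times U))\bs T_1$ are
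finite and connected but are not a family of expanders. The action of $\Ga$ on
$G_2$ by translations has no local spectral gap.

The difficulty in Theorem~\ref{Theo2} lies in the simplicity of the factors. The
strong spectral gap fails easily when a factor has a large solvable quotient, as
for the lattices of Leary and Minasyan \cite{LM} or those attached to lamplighter
automata \cite{BDR,CV}. The positive results known to us rest on Property (T), or
on an algebraic factor. A recent instance is the expansion of the Bellaterra and
Aleshin graphs, which Kharlampovich and Vdovina \cite{KV1,KV2} prove by
identifying the former with arithmetic graphs. We do not know of an earlier simple
lattice in a product of two trees for which the strong spectral gap was proved or
disproved. Our methods leave open the case of a cocompact lattice with \emph{both}
factors locally $\infty$-transitive, and the case of Kac--Moody groups with
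$c_{ij}c_{ji}>4$.

Section~\ref{S2} contains a criterion for a gap and an obstruction to it. The
criterion is Garland's local-to-global method, in the form used to prove
Property (T) in \cite{DJ,Kassabov}. There the local estimates come from finite
generalized polygons. In Section~\ref{S3} we apply the method to residues which
are infinite trees, and the local estimates come from Drinfeld's theorem.
Restricting to arithmetic subgroups in this way is in the spirit of \cite{BuSa}.
Theorem~\ref{Theo2} is proved in Section~\ref{S4}. We glue square complexes in the
manner of Burger and Mozes \cite{BM2}, so that a lamplighter automaton survives in
a quotient of an \emph{open} subgroup of each factor, but not in a quotient of the
factor itself.

\section{Strong spectral gap and congruence diagrams}\label{S2}

Let $\Ga$ be an irreducible lattice in a product $G=G_1\times G_2$ of totally
disconnected locally compact groups. We write its elements as
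$\ga=(\ga_1,\ga_2)$. For a compact open subgroup $U$ of $G_2$, set
$$\Ga(U)=\Ga\cap(G_1\times U).$$
This group projects with finite kernel onto a lattice in $G_1$. By irreducibility
we have $G=\Ga(G_1\times U)$, so that $\Ga\bs G=\Ga(U)\bs(G_1\times U)$. Hence the
$U$-invariant vectors in $L^2_0(\Ga\bs G)$ form a copy of the $G_1$-representation
$L^2_0(\Ga(U)\bs G_1)$. The union of these subspaces is dense.

Suppose that $G_1$ is a closed, type-preserving and chamber-transitive group of
automorphisms of a building $X$ of rank $n\geq2$, each of whose panels contains
$q+1$ chambers. We view a residue $R$ of type $\{i,j\}$ as a $(q+1)$-regular
bipartite graph, whose edges are its chambers and whose vertices are its panels.
Let $\Ga(U)_R$ be the stabilizer of $R$ in $\Ga(U)$. The quotient $\Ga(U)_R\bs R$
is a diagram of finite volume in the sense of \cite{Morgenstern,BL}: each vertex
or edge is weighted by the inverse of the order of its stabilizer. Averaging over
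the $q+1$ neighbours of a vertex of $R$ defines a self-adjoint operator $M_{U,R}$
on the $L^2$-space of the vertices of this diagram.

\begin{proposition}\label{Criterion}
Let $0\leq c<1/(n-1)$. Assume that the spectrum of $M_{U,R}$ is contained in
$[-c,c]\cup\{\pm1\}$ for every $U$ and every residue $R$ of rank two. Then $G_1$
has a spectral gap on $L^2_0(\Ga\bs G)$.
\end{proposition}

\begin{proof}
Let $I\subset G_1$ be the stabilizer of a chamber, and let $I_1,\dots,I_n$ be the
stabilizers of its panels. These are compact open subgroups which generate $G_1$.
Fix $U$, and let $\mathcal H$ be the space of $I$-invariant vectors in
$L^2(\Ga(U)\bs G_1)$. It is the weighted $L^2$-space of the set of
$\Ga(U)$-orbits of chambers. The projection $e_i$ onto the $I_i$-invariant vectors
is given by averaging over $i$-panels. Put $p_i=1-e_i$ and $L=\sum_ip_i$.

Let $i\neq j$. The space $\mathcal H$ is the orthogonal sum, over the
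$\Ga(U)$-orbits of residues $R$ of type $\{i,j\}$, of the $L^2$-spaces of the
edges of $\Ga(U)_R\bs R$. Each summand is invariant under $e_i$ and $e_j$. Let
$\Theta$ send a function on the vertices of $\Ga(U)_R\bs R$ to the function whose
value on an edge is the sum of the values at its endpoints. Then
$$\Theta\Theta^*=(q+1)(e_i+e_j),\qquad \Theta^*\Theta=(q+1)(1+M_{U,R}).$$
So the spectrum of $e_i+e_j$ lies in $[0,1+c]\cup\{2\}$, and that of $p_i+p_j$
lies in $\{0\}\cup[1-c,2]$. Therefore $(p_i+p_j)^2\geq(1-c)(p_i+p_j)$, that is,
$$p_ip_j+p_jp_i\geq -c(p_i+p_j).$$
Summing over all pairs gives $L^2\geq\delta L$, where $\delta=1-(n-1)c>0$. The
kernel of $L$ consists of the $G_1$-invariant functions, which are the constants.
As $\delta$ does not depend on $U$, we get
$\langle L\xi,\xi\rangle\geq\delta\Vert\xi\Vert^2$ for every $I$-invariant
$\xi\in L^2_0(\Ga\bs G)$. Almost $G_1$-invariant vectors, averaged over $I$, would
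violate this inequality.
\end{proof}

The obstruction is the familiar one coming from long cyclic covers.

\begin{proposition}\label{Obstruction}
Let $\Ga$ be a torsion-free cocompact irreducible lattice in $G_1\times G_2$, and
let $K$ be a compact open subgroup of $G_2$. Assume that there is a non-zero
homomorphism $\deg:\Ga(K)\to\ZZ$ with the following property: for every $j\geq1$,
some open subgroup $U_j$ of $K$ satisfies $\deg\Ga(U_j)\subset3^j\ZZ$. Then $G_1$
has almost invariant vectors in $L^2_0(\Ga\bs G)$.
\end{proposition}

\begin{proof}
We may take $U_j$ normal in $K$. Then $\Ga(K)/\Ga(U_j)=K/U_j$ by density. So there
is a continuous character $\chi_j$ of $K$ with
$\chi_j(\ga_2)=\exp(2\pi i\deg(\ga)/3^j)$ for $\ga\in\Ga(K)$. It is non-trivial
for large $j$. The group $\Ga(K)$ embeds in $G_1$ as a cocompact lattice; let
$\Omega\ni1$ be a relatively compact Borel fundamental domain. Set
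$$\varphi_j(\ga_1g,k)=\chi_j(\ga_2^{-1}k)
\qquad(\ga\in\Ga(K),\ g\in\Omega,\ k\in K).$$
This is a function of modulus $1$ on $\Ga(K)\bs(G_1\times K)=\Ga\bs G$.
Integration over $K$ shows that it has mean zero for large $j$.

Let $Q\subset G_1$ be compact. For $x\in\Ga\bs G$ and $g\in Q$, the quotient
$\varphi_j(x)/\varphi_j(xg)$ equals $\chi_j(\ga_2)$ for one of the finitely many
$\ga\in\Ga(K)$ with $\ga_1\in\Omega Q\Omega^{-1}$. Hence
$|\varphi_j(xg)-\varphi_j(x)|=O(3^{-j})$, uniformly in $x$ and in $g\in Q$.
\end{proof}

Note that $\varphi_j(1,\ga_2h)=\varphi_j(\ga_1^{-1},h)$ for $\ga\in\Ga$ and
$h\in G_2$. The functions $h\mapsto\varphi_j(1,h)$ on $G_2$ are therefore
asymptotically invariant under each element of $\Ga$, in the supremum norm. They
have modulus $1$, and mean zero on $K$. Thus the action of $\Ga$ on $G_2$ has no
local spectral gap in the sense of \cite{BIS}.

\section{Proof of Theorem~\ref{Theo1}}\label{S3}

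The two factors play symmetric roles, so we take $G_1=G_+$ and $G_2=G_-$. We check
the hypothesis of Proposition~\ref{Criterion} for $X=X_+$ and
$$c=\frac{2\sqrt q}{q+1}<\frac{2}{\sqrt q}<\frac1{n-1}.$$
Let $U$ be a compact open subgroup of $G_-$ and let $R$ be a residue of type
$\{i,j\}$. Since $\Lambda$ is chamber-transitive, we may assume, after conjugating
$U$, that $R$ contains the fundamental chamber.

\medskip\noindent
$\bullet$ \emph{First case: $c_{ij}c_{ji}\leq3$.}
Then $R$ is the incidence graph of a finite generalized polygon of order $(q,q)$.
Its eigenvalues other than $\pm(q+1)$ have absolute value at most
$\sqrt{c_{ij}c_{ji}\,q}$ \cite{FH}. The operator $M_{U,R}$ is the restriction of
the normalized adjacency operator of $R$ to an invariant subspace, and the bound
follows.

\medskip\noindent
$\bullet$ \emph{Second case: $c_{ij}=c_{ji}=-2$.}
Let $V\subset\Lambda$ be generated by the root groups of the negative real roots
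in $\ZZ\alpha_i+\ZZ\alpha_j$, where $\alpha_i,\alpha_j$ are the simple roots. We
use three known results. The first two are part of the structure theory of
Kac--Moody groups; see \cite[Chapters 7 and 8]{Marquis} and \cite{Rousseau}.
\begin{itemize}
\item[(a)] The group $V$ is the group of matrices in $\SL_2(\FF_q[s])$ which are
upper unipotent modulo $s$. The residue $R$, with its $V$-action, is the
Bruhat--Tits tree of $\SL_2(\FF_q((1/s)))$.
\item[(b)] The negative unipotent subgroup of Mathieu's maximal Kac--Moody group
is a profinite group acting continuously on $X_-$. Its closed subgroup attached to
the negative roots in $\ZZ\alpha_i+\ZZ\alpha_j$ is the corresponding group for the
submatrix of $C$ indexed by $\{i,j\}$. This is the group of matrices in
$\SL_2(\FF_q[[s]])$ which are upper unipotent modulo $s$, with its usual topology,
and it contains $V$ as in (a).
\item[(c)] For $N\geq1$, let $V_N\subset V$ be the principal congruence subgroup
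of level $s^N$ in $\SL_2(\FF_q[s])$. Then $V_N\bs R$ is a Ramanujan diagram: it
has finite volume, and the spectrum of its adjacency operator lies in
$[-2\sqrt q,2\sqrt q]\cup\{\pm(q+1)\}$. This is deduced in \cite{Morgenstern} from
Drinfeld's theorem \cite{Drinfeld}.
\end{itemize}
By (b), the map $V\to G_-$ is continuous for the $s$-adic topology. So $V_N$ maps
into $U$ for some $N$, and then $V_N\subset\Lambda(U)_R$. The group
$\Lambda(U)_R$ acts on $R$ with finite stabilizers, and $V_N\bs R$ has finite
volume. Hence $V_N$ has finite index in $\Lambda(U)_R$. Pulling functions back
from $\Lambda(U)_R\bs R$ to $V_N\bs R$ is therefore a multiple of an isometry, and
it commutes with the adjacency operators. The bound follows from (c).

\medskip
Proposition~\ref{Criterion} now gives Theorem~\ref{Theo1}.\qed

\section{Proof of Theorem~\ref{Theo2}}\label{S4}

\paragraph{Square presentations.}
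For a finite set $A$, let $F(A)$ be the free group on $A$ and put
$A^\pm=A\sqcup A^{-1}$. A \emph{square presentation} on $A\times B$ has generators
$A\sqcup B$ and relators of the form $aba'b'$, with $a,a'\in A^\pm$ and
$b,b'\in B^\pm$. It is required that each word $ab$, with $a\in A^\pm$ and
$b\in B^\pm$, occurs exactly once among the cyclic subwords of the relators and
their inverses. This notion is symmetric in $A$ and $B$.

We recall the basic properties of the group $\Pi$ so presented
\cite[Section 6]{BM2}. The groups $F(A)$ and $F(B)$ embed in $\Pi$, they intersect
trivially, and $\Pi=F(A)F(B)=F(B)F(A)$. The coset spaces $\Pi/F(B)$ and $\Pi/F(A)$
are thereby the vertex sets of the Cayley trees $Y_1$ of $F(A)$ and $Y_2$ of
$F(B)$. The group $\Pi$ acts on both trees, and it is simply transitive on the
vertices of $Y_1\times Y_2$. For $\ga\in F(A)$ and $w\in F(B)$, write
$$\ga w=\ga(w)\,\ga|_w,\qquad \ga(w)\in F(B),\quad\ga|_w\in F(A).$$
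Then $\ga$ maps the vertex $w$ of $Y_2$ to $\ga(w)$. It maps the edge labelled $b$
at $w$ to the edge labelled $\ga|_w(b)$ at $\ga(w)$. In particular $F(A)$ permutes
$B^\pm$; we call this its \emph{local action}.

If $A\times B$ is partitioned into rectangles, each carrying a square
presentation, then the union of their relators is a square presentation on
$A\times B$. Here is the simplest kind of rectangle. Let $Z\subset B$, and let
$\sigma$ be a permutation of $Z^\pm$ commuting with inversion. We say that
\emph{$a$ conjugates $Z$ by $\sigma$} if $\{a\}\times Z$ carries the relations
$aba^{-1}=\sigma(b)$. In that case, the local actions of the letters of $Z$ fix
$a^{\pm1}$. We use the same terminology with $A$ and $B$ exchanged.

We will use two theorems.
\begin{itemize}
\item (Burger--Mozes \cite[Section 6]{BM2}.) There is a square presentation on
some $A'\times B'$, with $|A'|,|B'|\geq3$, whose group $\Sigma$ has a simple
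subgroup of finite index, and whose two local actions have images
$\Alt(A'^\pm)$ and $\Alt(B'^\pm)$.
\item (Bader--Shalom \cite[Theorem 1.1]{BS}.) Let $H_1,H_2$ be non-discrete,
compactly generated, totally disconnected locally compact groups, in which every
non-trivial closed normal subgroup is cocompact. Then every non-trivial normal
subgroup of a cocompact irreducible lattice in $H_1\times H_2$ has finite index.
\end{itemize}

\paragraph{The presentation.}
Take sets of letters
$$E=\{a_0,a_1,a_2,f,p_1,p_2,x,x',d,h_1,h_2\},\qquad
B_0=\{b_{v,i}:\ v\in\FF_3,\ 1\leq i\leq6\},$$
where the index of $a_u$ is read in $\FF_3$. Let $E^*$ and $A_0=B_0^*$ be starred
copies of them. Put
$$A_1=E\sqcup A',\qquad B_1=E^*\sqcup B',\qquad
A=A_0\sqcup A_1,\qquad B=B_0\sqcup B_1,$$
and $\beta_v=\{b_{v,1},\dots,b_{v,6}\}$. Impose the following relations.
\begin{itemize}
\item[(R1)] $a_ub_{v,i}=b_{2u-v,i}\,a_{v-u}$ for all $u,v,i$.
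\item[(R2)] $f$ conjugates $B_0$ by $b_{v,i}\mapsto b_{-v,i}^{-1}$.
\item[(R3)] $p_1$ and $p_2$ conjugate $\beta_0$ by two permutations which generate
$\Sym(\beta_0)$.
\item[(R4)] $x$ conjugates each pair $\{b_{v,1},b_{v,2}\}$, and one chosen pair of
letters of $B'$, by the transposition.
\item[(R5)] $b_{0,6}$ conjugates $\{x,x'\}$ by the transposition, and $d^*$
conjugates $\{f,x,x'\}$ cyclically, so that
$$fd^*=d^*x,\qquad xd^*=d^*x',\qquad x'd^*=d^*f.$$
\end{itemize}
Impose also the mirror images of (R1)--(R5), obtained by exchanging starred and
unstarred letters and using a pair of letters of $A'$ in (R4). Finally:
\begin{itemize}
\item[(R6)] $A'\times B'$ carries the presentation of $\Sigma$.
\item[(R7)] The letters $h_1,h_2,h_1^*,h_2^*$ conjugate, respectively,
$$B_1\setminus\{h_2^*\},\qquad B_1\setminus\{h_1^*\},\qquad
A_1\setminus\{h_1\},\qquad A_1\setminus\{h_2\},$$
each by a single cycle in which the letters of $B'$, or of $A'$, are consecutive.
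\item[(R8)] $a$ and $b$ commute for all remaining pairs $(a,b)\in A\times B$.
\end{itemize}
For fixed $i$, (R1) is a square presentation on a $3\times3$ rectangle. Indeed,
either of $u,v-u$ together with either of $v,2u-v$ determines $(u,v)$. The
rectangles are pairwise disjoint. Those of (R7) are disjoint from one another,
and no other rule except (R8) involves $h_j$ or $h_j^*$. Those of (R1)--(R5) are
visibly disjoint and lie in $E\times B_0$, $\{x\}\times B'$ and
$\{f,x,x'\}\times\{d^*\}$, so they do not meet their mirror images or
$A'\times B'$.

We thus have a square presentation on $A\times B$. Let $\Pi$ be its group, and let
$F=F(A)$. For the second example of the theorem, delete $A_0$ and all the relations
which involve it. We give the arguments for the action on $Y_2$. They apply to
$Y_1$ with the alphabets exchanged. The only exception is $Y_1$ in the second
example, where the statements involving $A_0$ are omitted and not needed.

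In each relator, the two $A$-letters lie in the same set $A_j^\pm$, and the two
$B$-letters lie in the same set $B_k^\pm$. So each $A_j\times B_k$, and also
$A\times B_0$, carries a square presentation, whose group is the subgroup of $\Pi$
generated by these letters.

\paragraph{A $3$-adic character.}
Let $\deg:F\to\ZZ$ send $a_0,a_1,a_2$ to $1$ and the other letters of $A$ to $0$.
The relations (R1) describe a lamplighter automaton of the kind found in
\cite{BDR}, and the next lemma uses its affine model.

\begin{lemma}\label{adic}
Let $n=3^j$. If $\ga\in F$ fixes the vertices $w=b_{0,1}^{\,n}$ and
$w'=b_{1,1}b_{0,1}^{\,n-1}$ of $Y_2$, then $n$ divides $\deg\ga$.
\end{lemma}

\begin{proof}
In the field $\FF_3(t)$, put $y=(1+t)/(1-t)$. Let $z\mapsto\bar z$ be the
automorphism with $\bar t=-t$; thus $\bar y=y^{-1}$. Define bijections of
$\FF_3(t)$ by
$$\psi(a_u)z=tz+u(1-t),\qquad\psi(f)z=y^{-1}\bar z,\qquad
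\psi(b_{v,i})z=yz+v,$$
and let $\psi(a)$ be the identity for the other letters $a\in A$. Relation (R1) is
respected because
$$vt+u(1-t)=(v-u)(1+t)+(2u-v).$$
Relation (R2) is respected because $\psi(f)$ is an involution and
$\psi(f)\psi(b_{v,i})\psi(f)z=y^{-1}(z+v)$. The other relations on $A\times B_0$
hold trivially. So $\psi$ is an action of $\langle A,B_0\rangle$.

Let $\nu_1$ and $\nu_{-1}$ be the valuations at $t=1$ and $t=-1$. The additive
group
$$O=\{z:\ \nu_1(z)\geq1,\ \nu_{-1}(z)\geq0\}$$
is invariant under $\psi(F)$. Since $\ga w=w\,\ga|_w$, the map $\psi(\ga)$
preserves $\psi(w)O=y^nO$. Likewise it preserves $\psi(w')O=y^nO+1$.

Put $k=\deg\ga$. By the formulas for the generators, $\psi(\ga)$ has one of the
forms
$$z\mapsto\pm t^kz+z_0,\qquad z\mapsto\pm t^ky^{-1}\bar z+z_0.$$
The second form is excluded, since it maps $y^nO$ onto a coset of $y^{-n}O$. For
the first, we obtain $z_0\in y^nO$ and then $\pm t^k-1\in y^nO$. With $s=1+t$, this
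gives $\pm(1-s)^k\equiv1$ modulo $s^n$, where the sign must now be $+$. If
$k=3^lk'$ with $k'$ prime to $3$, then $(1-s)^k=(1-s^{3^l})^{k'}$, so $(1-s)^k-1$
has valuation exactly $3^l$. Hence $k=0$ or $l\geq j$.
\end{proof}

\paragraph{The local action.}
We call \emph{blocks} the seven subsets $\beta_v$, $\beta_v^{-1}$ ($v\in\FF_3$)
and $B_1^\pm$ of $B^\pm$. The local action of each letter of $A$ preserves
$B_1^\pm$ and permutes the other six blocks. It also preserves the partition of
these six into the \emph{triples} $\{\beta_v\}_v$ and $\{\beta_v^{-1}\}_v$. So the
edges at each vertex of $Y_2$ are divided into blocks and triples in a
$\Pi$-invariant way. A vertex stabilizer permutes the blocks through a subgroup of
the solvable group $\Sym(3)\wr\ZZ/2\ZZ$.

By (R1), $a_u(b_{v,i})=b_{2u-v,i}$ and $a_u(b_{v,i}^{-1})=b_{v-2u,i}^{-1}$. Hence
\begin{equation}\label{square}
a_1^2(b_{v,i})=b_{v,i},\qquad a_1^2(b_{v,i}^{-1})=b_{v-1,i}^{-1}.
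\end{equation}
The letter $f$ exchanges the two triples.

For $b\in B^\pm$, the edge from the vertex $b$ to the vertex $1$ has label
$b^{-1}$. Put $D_b=\prod_\beta\Alt(\beta\setminus\{b^{-1}\})$, the product being
over all blocks. This is a product of non-abelian simple groups, which we regard as
permuting the edges at the vertex $b$.

\begin{lemma}\label{local}
Let $N$ be the kernel of the local action of $F(A_1)$ on $B^\pm$. The group
induced by $[N,N]$ on the ball of radius $2$ around the vertex $1$ of $Y_2$
contains $\prod_{b\in B^\pm}D_b$.
\end{lemma}

\begin{proof}
Let $P\subset\Sym(B^\pm)$ be the image of $F(A_1)$. We first show that $P$ contains
$\Alt(\beta)$, acting trivially outside $\beta$, for each block $\beta$.

The letters $p_1,p_2$ induce a copy of $\Sym(6)$ acting diagonally on
$\beta_0\cup\beta_0^{-1}$. By \eqref{square}, its conjugate by $a_1^2$ acts
diagonally on $\beta_0\cup\beta_{-1}^{-1}$. The commutator of these two groups is
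$\Alt(\beta_0)$. Moreover, $P$ is transitive on the six blocks in $B_0^\pm$.

The letters of $A'$ induce $\Alt(B'^\pm)$. Alternating groups on two overlapping
sets, each with at least three points, generate the alternating group on the union.
Conjugating by the powers of $h_1$ and $h_2$, we therefore obtain
$\Alt(B_1^\pm)$. In particular, the orbits of $P$ are $B_0^\pm$ and $B_1^\pm$.

Let $L$ be the group induced by $N$ on the ball of radius $2$. An element of $L$ is
a family indexed by $b\in B^\pm$, whose $b$-component is the local action of
$\ga|_b$. Since the $D_b$ are perfect, it suffices to show that $L$ contains each
$D_b$. By transitivity, we may assume that $b=b_{0,6}$ or $b=d^{*-1}$. For
$Z\subset B^\pm$, let $L_Z$ be the normal subgroup of $L$ consisting of the
families which are trivial outside $Z$.

The letter $x'$ lies in $N$, and its image lies in $L_Z$ for
$$Z=\{b_{0,6},d^*,h_1^*,h_2^*\}^\pm.$$
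By (R5), $x'|_b=x$. The local action of $x$ fixes $b^{-1}$, preserves every block,
and is non-trivial on every block. Taking commutators with the simple factors of
$D_b$, we see that any permutation group which contains this element and is
normalized by $D_b$ contains $D_b$.

Now $\ga\mapsto\ga|_b=b^{-1}\ga b$ maps the stabilizer of $b$ in $F(A_1)$ onto the
stabilizer of $b^{-1}$. So the $b$-component of $L$ is normalized by the
stabilizer of $b^{-1}$ in $P$, which contains $D_b$. Hence the $b$-component of
$L$ contains $D_b$. The $b$-component of $L_Z$ is normal in it, and so contains
$D_b$ too.

The set $Z$ meets each block of $B_0^\pm$ in at most one point. It meets
$B_1^\pm$, which has more than twelve points, in six. So there is $g\in F(A_1)$
with $g(b)=b$ and $g(Z)\cap Z=\{b\}$. The $b$-component of
$L_{g(Z)}=gL_Zg^{-1}$ also contains $D_b$. Since
$[L_Z,L_{g(Z)}]\subset L_{\{b\}}$ and $D_b$ is perfect, $L_{\{b\}}$ contains $D_b$.
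\end{proof}

\paragraph{The lattice.}
The group $\Pi$ has infinite dihedral quotients, which we remove by passing to
subtrees. Let $D_\infty$ be the free product of two groups of order $2$, with
generators $s_0,s_1$. Define $\kappa_2:\Pi\to D_\infty$ by sending $A$ to $1$ and
$B_j$ to $s_j$, and define $\kappa_1$ symmetrically. The \emph{type} of a vertex
$w$ of $Y_i$ is $\kappa_i(w)$. Let $T_i$ be the connected component of the vertex
$1$ in the subgraph spanned by the vertices of types $1,s_0,s_1$. In $T_2$, a vertex
of type $1$ keeps all its edges, and a vertex of type $s_j$ keeps those with labels
in $B_j^\pm$. Thus the edges of $T_2$ at any vertex form a union of blocks.

Let $\Delta$ be the stabilizer of $T_1\times T_2$ in
$\ker\kappa_1\cap\ker\kappa_2$. An element of this intersection preserves types,
so it lies in $\Delta$ as soon as it maps one vertex of $T_1\times T_2$ into
$T_1\times T_2$. It follows that $\Delta$ is simply transitive on the vertices of
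$T_1\times T_2$ with any given pair of types. It also follows that
\begin{equation}\label{inside}
\langle A_1,B_j\rangle\cap\ker\kappa_1\cap\ker\kappa_2\subset\Delta
\qquad(j=0,1).
\end{equation}
Since $\Delta$ preserves types, it acts freely and cocompactly on the contractible
square complex $T_1\times T_2$. So $\Delta$ is torsion-free and finitely presented.
Let $H_i$ be the closure of its image in $\Aut(T_i)$. Then $H_i$ is compactly
generated, its orbits of vertices are the types, and $\Delta$ is a cocompact
irreducible lattice in $H_1\times H_2$.

Write $H=H_2$ and $T=T_2$. For an edge $\eps$ at a vertex $u$ of $T$, put
$D(u,\eps)=\prod_\beta\Alt(\beta\setminus\{\eps\})$, over the blocks $\beta$ of
edges of $T$ at $u$. Let $z$ be a vertex or the midpoint of an edge, and let
$r\geq1$ be such that the sphere $S(z,r)$ consists of vertices. Let $H(z,r)$ be the
pointwise stabilizer of the ball $B(z,r)$, and put
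$$D(z,r)=\prod_{u\in S(z,r)}D(u,\eps_u),$$
where $\eps_u$ is the edge at $u$ pointing towards $z$. The next lemma adapts
\cite[Section 3.3]{BM1} to local actions which are not transitive.

\begin{lemma}\label{spheres}
For all such $z$ and $r$, the group induced by $H(z,r)$ on $B(z,r+1)$ contains
$D(z,r)$. In particular, $H$ is not discrete.
\end{lemma}

\begin{proof}
By \eqref{inside}, $\Delta$ contains $[N,N]$ and $b[N,N]b^{-1}$ for every
$b\in B$. So Lemma~\ref{local} gives the case $r=1$ at a vertex of each type, and
hence at all vertices.

We continue by induction, in steps of $1/2$. Let $r\geq3/2$, and let
$z_1,\dots,z_k$ be the points at distance $1/2$ from $z$. Let $S_j$ be the set of
vertices of $S(z,r)$ whose geodesic to $z$ passes through $z_j$. Write accordingly
$D(z,r)=D_1\times\dots\times D_k$. The sphere $S(z_j,r-\frac12)$ consists of $S_j$
and of the predecessors, seen from $z$, of the vertices of $S(z,r)\setminus S_j$.
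By induction, every element of $D_j$ is induced by an element of
$H(z_j,r-\frac12)$ which fixes all the edges at these predecessors. Such an
element lies in $H(z,r)$.

Let $L$ be the group induced by $H(z,r)$ on $B(z,r+1)$. We have just seen that its
restriction to the edges at $S_j$ contains $D_j$. Since blocks are permuted through
a solvable group, some term of the derived series of $L$ lies in
$L'=L\cap D(z,r)$. As $D_j$ is perfect, $L'$ projects onto each $D_j$.

Suppose that $L'\neq D(z,r)$. Then $L'$ is a proper subdirect product of
non-abelian finite simple groups, so its projections to two distinct simple factors
have the same kernel. These factors sit at vertices $u\in S_j$ and $u'\in S_{j'}$,
and $j\neq j'$ because $L'$ maps onto $D_j$. By induction, some
$g\in H(z_j,r-\frac12)$ fixes all the edges at $u$ and maps $u'$ to another vertex
$u''$ with the same predecessor. Since $r\geq3/2$, we have $u''\in S_{j'}$. The
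element $g$ fixes $z$, so it normalizes $L'$. Therefore the projections of $L'$ to
a factor at $u'$ and to a factor at $u''$ have the same kernel. This is impossible,
since $L'$ maps onto $D_{j'}$.
\end{proof}

\paragraph{Normal subgroups.}

\begin{lemma}\label{normal}
Every non-trivial closed normal subgroup $M$ of $H$ is cocompact.
\end{lemma}

\begin{proof}
\emph{Some non-trivial element of $M$ fixes a vertex.}
There are no inversions, so suppose that $m\in M$ is hyperbolic. Let $z$ be a
vertex on its axis and $r$ its translation length. By Lemma~\ref{spheres}, some
$g\in H(z,r)$ moves a vertex of the axis. Then $g$ does not preserve the axis, so
$gmg^{-1}m^{-1}$ is a non-trivial element of $M$. It fixes $z$.

\smallskip
\emph{For every vertex $u$, the stabilizer $M_u$ is transitive on each block at
$u$.}
Let $1\neq m\in M$ fix a vertex $z$. If $m$ moves a vertex, it moves all the
vertices beyond it as seen from $z$. So it moves a vertex $u$ of any prescribed
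type. Let $r$ be the distance from $z$ to $u$, and let $\sigma\in D(u,\eps_u)$.
Choose $g\in H(z,r)$ inducing $\sigma$ at $u$ and the identity at the other
vertices of $S(z,r)$. Since $mu\neq u$, the element $gmg^{-1}m^{-1}$ of $M$ fixes
$u$ and induces $\sigma$ there. Thus the group induced by $M_u$ on the edges at $u$
contains $D(u,\eps_u)$. By Lemma~\ref{spheres}, it is normalized by $D(u,\eps)$ for
every edge $\eps$ at $u$. So it is transitive on each block. As $H$ is transitive
on each type, the claim holds at all vertices.

For the tree $T_1$ of the second example, there is a single block at each vertex.
Then $M$ is transitive on edges and the proof is complete. In the other cases we
must also mix the blocks.

\smallskip
\emph{At a vertex $u$ of type $1$, the group $M_u$ is transitive on the edges
labelled by $B_0^\pm$.}
Let $\tau_u:H_u\to\ZZ/2\ZZ$ record whether the two triples at $u$ are exchanged.
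We have $\tau_{hu}(hgh^{-1})=\tau_u(g)$ for $h\in H$. Consider the vertices $o=1$
and $o'=d^*d^*$, both of type $1$. They are neighbours of the vertex $d^*$, whose
edges in $T$ form a single block. So $mo=o'$ for some $m\in M$.

The element $\ga=fp_1$ lies in $\Delta$ by \eqref{inside}. By (R5) and (R8),
$$\ga\,d^*d^*=d^*d^*\,x'p_1.$$
Hence $\ga$ fixes $o$ and $o'$, with $\tau_o(\ga)=1$ and $\tau_{o'}(\ga)=0$. It
follows that $g=\ga m^{-1}\ga^{-1}m$ lies in $M_o$ and exchanges the two triples.
By \eqref{square}, the commutator of $g$ with $a_1^2\in\Delta$ permutes each triple
cyclically. So $M_o$ is transitive on the six blocks. Together with the previous
step, this proves the claim.

\smallskip
Finally, fix a vertex $w$ of type $s_0$. Let $\mathcal O$ be the union of the
$M$-orbits of its neighbours. Let $u$ be a neighbour of $w$, and let $u,w',u'$ be a
path. If $w'$ has type $s_1$, then $u'\in M_{w'}u$. If $w'$ has type $s_0$, then
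some element of $M_u$ maps $w'$ to $w$. In both cases $u'\in\mathcal O$. By
connectedness, $\mathcal O$ contains all the vertices of type $1$. So $M$ has
finitely many orbits on $T$, and it is cocompact in $H$.
\end{proof}

\paragraph{End of the proof.}
By Lemmas~\ref{spheres} and \ref{normal}, the theorem of Bader and Shalom applies
to $\Delta\subset H_1\times H_2$. The infinite simple subgroup of $\Sigma$ has
finite, hence trivial, image under $\kappa_1$ and $\kappa_2$. So it lies in
$\Delta$ by \eqref{inside}. The intersection $\Ga$ of all subgroups of finite index
in $\Delta$ is therefore a non-trivial normal subgroup. Hence $\Ga$ has finite
index in $\Delta$, and it has no proper subgroup of finite index. Let $G_i$ be the
closure of the image of $\Ga$ in $H_i$. It is an open normal subgroup of finite
index, and $\Ga$ is a cocompact irreducible lattice in $G_1\times G_2$.

We show that $G_i$ is topologically simple. It acts cocompactly on a tree without
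leaves, so it preserves no proper subtree. It fixes no end, since its vertex
stabilizers are transitive on blocks by the proof of Lemma~\ref{normal}. These two
properties pass to every non-trivial normal subgroup of $G_i$
\cite[Lemme 4.4]{Tits}. Such a subgroup has trivial centralizer in $G_i$, because
it would preserve the axis or the fixed subtree of a centralizing element. Hence two
non-trivial normal subgroups of $G_i$ cannot intersect trivially, and the same then
holds for any finite number of them.

Let $M$ be a non-trivial closed normal subgroup of $G_i$. The intersection of its
finitely many $H_i$-conjugates is non-trivial, so it is cocompact by
Lemma~\ref{normal}. Thus $G_i/M$ is a profinite group in which $\Ga$ has dense
image. Since $\Ga$ has no non-trivial finite quotient, $M=G_i$. This proves (i).

We can now apply the theorem of Bader and Shalom to $\Ga\subset G_1\times G_2$.
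Every non-trivial normal subgroup of $\Ga$ has finite index, so it equals $\Ga$.
This proves (ii).

Let $K$ be the stabilizer in $G_2$ of the vertex $1$ of $T_2$. Then
$\Ga(K)=\Ga\cap F$. This group contains a non-trivial power of $a_0^2\in\Delta$, so
$\deg$ is non-zero on it. The two vertices in Lemma~\ref{adic} belong to $T_2$, and
their common stabilizer in $K$ is an open subgroup $U_j$ with
$\deg\Ga(U_j)\subset3^j\ZZ$. By Proposition~\ref{Obstruction}, $G_1$ has almost
invariant vectors in $L^2_0(\Ga\bs G)$. This holds in both examples. In the first,
the mirror argument gives the same conclusion for $G_2$, which proves (iii).

In the second example, $T_1=Y_1$ is regular and has a single block at each vertex.
By Lemma~\ref{spheres}, $H_1$ is locally $\infty$-transitive. This property passes
to the open subgroup of finite index $G_1$ \cite[Proposition 3.1.2]{BM1}.
Theorem~\ref{Theo2} is proved.\qed

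\end{document}
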